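\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hilb}{\mathscr{H}}
\newcommand{\alg}{\mathfrak{B}}
\newcommand{\spin}{\mathfrak{s}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\jf}{\mathfrak{j}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\lin}{\mathcal{L}}
\newcommand{\bigO}{\mathcal{O}}

\title{The Kondo Hamiltonian has a universal ultraviolet limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

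\begin{document}
\maketitle

\begin{abstract}
We construct the Kondo Hamiltonian without ultraviolet cutoff, for any impurity spin and any number $n$ of channels. If the cutoff $\Lambda$ tends to infinity and the coupling $J$ tends to zero so that the Kondo temperature $C\Lambda J^{n/2}\ue^{-1/J}$ has a positive limit, then the Hamiltonians, with their ground state energy subtracted, converge in norm resolvent sense on the free Fock space. The limit is interacting and asymptotically free, and it depends on the particle-hole symmetric band only through the Kondo temperature. The proof applies a factorisation from the method of interior boundary conditions to one energy shell after the other.
\end{abstract}

\section{Introduction}

A quantum field theory is called asymptotically free if its ultraviolet (UV) cutoff can be removed by sending the bare coupling to zero, with a limit that still interacts. The dimensionless coupling constant is then traded for an energy scale, which is invisible in every order of perturbation theory.

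One of the simplest examples is the Kondo model~\cite{Kondo} of a magnetic impurity in a metal. A spin $\mathbf S$ is coupled at one point to $n$ channels of electrons, whose states of negative energy are filled. The formal Hamiltonian is
\begin{equation}\label{eq:formal}
 H=\sum_{\sigma,i}\int_\R k:\!\psi_{\sigma i}^*(k)\psi_{\sigma i}(k)\!:\ud k+J\,\mathbf S\cdot\mathbf s(0),
\end{equation}
where $\mathbf s(0)$ is the spin density of the electrons at the impurity and $J>0$. The two terms scale in the same way, and the perturbation series diverges logarithmically with the cutoff $\Lambda$. The work of Abrikosov and Migdal~\cite{AM}, Anderson~\cite{And}, Wilson~\cite{Wil}, and Nozi\`eres and Blandin~\cite{NB} led to the following prediction. For small $J$ and at energies far below $\Lambda$, the model depends on $J$, $\Lambda$ and the shape of the band only through the Kondo temperature
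\[
 T_K=C\Lambda J^{n/2}\ue^{-1/J}.
\]
In particular, there should be a continuum theory for each value of $T_K$.

The Bethe ansatz of Andrei~\cite{Andrei} and Wiegmann~\cite{Wieg} gives formulas for the thermodynamics of this theory. It uses a cutoff adapted to integrability and does not prove convergence of the Hamiltonians. The closest rigorous result we know of is due to Benfatto, Gallavotti and Jauslin~\cite{BGJ}, who analysed a hierarchical version of the model. Asymptotic freedom has also been established for the Euclidean correlation functions of the Gross-Neveu model~\cite{GK,FMRS}. On the level of operators, the methods of Nelson~\cite{Nel} and of interior boundary conditions~\cite{TT,LS,La23} treat interactions that become weak at high energy by a power law, so that subtracting a constant suffices (see also~\cite{FHV} for wave function renormalisation). They do not cover the scale-invariant interaction in~\eqref{eq:formal}. To our knowledge, the existence of the continuum Kondo Hamiltonian has remained open.

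In this article we construct this operator, prove that it is universal, and derive the formula for $T_K$, including the power $n/2$. The starting point is an idea of Lampart~\cite{La21}. He writes the Nelson Hamiltonian, up to a constant, as $(1-G)^*L(1-G)$ plus a remainder, where $L$ is the free operator. The diagonal part of the remainder obstructs his Neumann series argument, so he moves the offending piece into $L$ and changes $G$ accordingly. We make this move once for every energy shell. The iteration of Schur complements goes back to Bach, Fr\"ohlich and Sigal~\cite{BFS}, who treat interactions that shrink under rescaling. Here the interaction does not shrink, and we need an algebra of effective interactions in which the logarithmic flow of $J$ can be followed exactly.

\section{Results}

We first define the Hamiltonians with cutoff. The main theorem is stated in Section~\ref{sect:main}.

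\subsection{Notation and definition of the Hamiltonians}

Fix $n\in\mathbb N$ and $S\in\{\frac12,1,\frac32,\dots\}$. Let $S_1,S_2,S_3$ be the spin matrices on $\spin=\C^{2S+1}$, and set
\[
 \kappa:=\tfrac n2S(S+1).
\]
Let $\mathscr F$ be the fermionic Fock space over $L^2(\R_+;\C^{4n})$, with vacuum $\Omega$ and annihilation operators $c_a(k)$, $a=1,\dots,4n$. The Hilbert space and the free Hamiltonian are
\[
 \hilb=\spin\otimes\mathscr F,\qquad L=\ud\Gamma(k).
\]
To recover the electrons, split the $c_a$ into two families $c'_{\sigma i},c''_{\sigma i}$ with $\sigma\in\{\uparrow,\downarrow\}$, $i\le n$, and put for $k>0$
\[
 \psi_{\sigma i}(k)=\tfrac1{\sqrt2}\big(c'_{\sigma i}(k)+\ui c''_{\sigma i}(k)\big),\qquad
 \psi_{\sigma i}(-k)=\tfrac1{\sqrt2}\big(c'^*_{\sigma i}(k)+\ui c''^*_{\sigma i}(k)\big).
\]
Then $\Omega$ is the filled Fermi sea and $L$ is the first term of~\eqref{eq:formal}.

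A \emph{band function} is a real $f\in L^2(\R_+)$ with $f(k)=1+\bigO(k)$ as $k\to0$. Its square is the local density of states of a particle-hole symmetric band, normalised at the Fermi level. With $\psi_{\sigma i}=\int_\R f(|k|/\Lambda)\psi_{\sigma i}(k)\ud k$ and the Pauli matrices $\sigma^j$, we define
\begin{equation}
 H_\Lambda(J):=L+JI_{f,\Lambda},\qquad
 I_{f,\Lambda}:=\frac12\sum_{j,i,\sigma,\sigma'}S_j\otimes\psi^*_{\sigma i}\,\sigma^j_{\sigma\sigma'}\,\psi_{\sigma' i}.
\end{equation}
Since $I_{f,\Lambda}$ is bounded, $H_\Lambda(J)$ is self-adjoint on $D(L)$. For the sharp cutoff $f=1_{(0,1)}$ we write $I_\Lambda$.

It is convenient to use the Majorana fields $\gamma_a=\int_0^\infty f(k/\Lambda)(c_a^*+c_a)\ud k$. Let $-\ui\tau^j$ be the real $4n\times4n$ matrix that represents $-\frac\ui2\sigma^j\otimes1_n$ on $\C^{2n}=\R^{4n}$. Then
\begin{equation}\label{eq:majorana}
 I_{f,\Lambda}=\frac12\sum_{a,a'}M_{aa'}\gamma_a\gamma_{a'},\qquad M:=\sum_jS_j\otimes\tau^j .
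\end{equation}
The $\tau^j$ are imaginary and antisymmetric, and $\tau^j\tau^k=\frac14\delta_{jk}+\frac\ui2\sum_l\epsilon_{jkl}\tau^l$. Consequently
\begin{equation}\label{eq:spin}
 M^2=\tfrac14S(S+1)-\tfrac12M,\qquad \operatorname{tr}\tau^j\tau^k=n\delta_{jk}.
\end{equation}

We denote by $\hilb_\mu\subset\hilb$ the subspace of states with no fermion of momentum $k>\mu$, and by $P_\mu$ its projection. For $s>0$, $U_s$ is the second quantisation of the dilation $\varphi\mapsto s^{-1/2}\varphi(\cdot/s)$. For a unit vector $u\in\spin$ we write $\Omega_u=u\otimes\Omega$.

\subsection{The ultraviolet limit}\label{sect:main}

\begin{definition}
The Kondo temperature of $H_\Lambda(J)$, $J>0$, is
\[
 T_K(\Lambda,J):=\ue^{c_f}\Lambda J^{n/2}\ue^{-1/J},\qquad
 c_f:=\int_0^\infty\big(f(k)^2-1_{(0,1)}(k)\big)\frac{\ud k}k.
\]
\end{definition}

\begin{thm}\label{thm:main}
There is a family of non-negative self-adjoint operators $H_T$, $T\ge0$, on $\hilb$, depending only on $n$ and $S$, with the following properties.
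\begin{enumerate}[label=\alph*)]
\item Let $f$ be any band function, and let $J_\Lambda>0$ satisfy $T_K(\Lambda,J_\Lambda)\to T\in[0,\infty)$ as $\Lambda\to\infty$. Then, in norm resolvent sense,
\[
 H_\Lambda(J_\Lambda)-\inf\sigma\big(H_\Lambda(J_\Lambda)\big)\to H_T.
\]
\item $H_0=L$, and $H_{sT}=sU_sH_TU_s^*$ for all $s>0$.
\item For $T>0$ we have, in norm as $\lambda\to\infty$,
\begin{equation}\label{eq:asymp}
 P_\lambda\frac\lambda{H_T+\lambda}\Omega_u
 =\Omega_u-\frac1{\log\lambda}\Big(\kappa+(L+\lambda)^{-1}I_\lambda\Big)\Omega_u+o\Big(\frac1{\log\lambda}\Big).
\end{equation}
Moreover, $H_T\ne H_{T'}$ whenever $T\ne T'$.
\end{enumerate}
\end{thm}

The vector $(L+\lambda)^{-1}I_\lambda\Omega_u$ is a non-zero two-fermion state whose norm does not depend on $\lambda$. Thus~\eqref{eq:asymp} says that at energy $\lambda$ the impurity interacts with the electrons through the Kondo coupling, with strength $1/\log\lambda$. The term with $\kappa$ shows that $\Omega_u$ is not in the form domain of $H_T$.

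The mechanism of the proof can be seen in a single shell. Let $f=1_{(0,1)}$ and $K=L+\lambda$, and eliminate the modes with $\rho\Lambda<k<\Lambda$ by a Schur complement. To second order, this replaces $J$ by $J+J^2\log(1/\rho)$. It also produces the diagonal term
\[
 -\kappa J^2\int_{\rho\Lambda}^\Lambda\int_{\rho\Lambda}^\Lambda\frac{\ud k\,\ud k'}{k+k'+K}.
\]
This has size $J^2\Lambda$, so after a few more shells it would be larger than the spectral gap that controls the expansion. We remove it by absorbing it into the free operator, as explained in Section~\ref{sect:repr}. A second difficulty is that the dressing operator of the shell at energy $\mu$ has norm of order $1/\log\mu$, which is not summable over the shells. However, it maps into the orthogonal complement of its domain, and therefore square summability is enough.

\begin{rem}
By scaling, the theorem is equivalent to a statement about a fixed band at weak coupling. Put $\Lambda=1$ and $T_K=T_K(1,J)$. After subtracting the ground state energy, dividing by $T_K$ and conjugating with $U_{1/T_K}$, the Hamiltonian converges as $J\to0$ to a limit that is the same for all bands. This is the universality predicted in~\cite{Wil}.
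\end{rem}

\begin{rem}
The theorem determines $H_T$ at all energies, but our expansions describe it only at energies well above $T$. We prove nothing about the screening of the impurity at energies below $T$.
\end{rem}

\section{Proof of convergence}

Throughout, $0<\rho\le1/8$ is a small parameter, and we set
\[
 b=\log(1/\rho),\qquad\mu_m=\rho^{-m}.
\]
Constants denoted by $C$ or implied by $\bigO(\cdot)$ may depend on $n,S,f,T$ and $\rho$. Those denoted by $C_*$ or implied by $\bigO_*(\cdot)$ depend only on $n$ and $S$.

\subsection{A modified representation of the Hamiltonian}\label{sect:repr}

Effective interactions will be built from two kinds of \emph{letters}. The letters $\gamma_a$ have dimension $1/2$. The letters $y_{a,h,\pm}$, where $h:[0,1]\to[-1,1]$ is measurable, have dimension $3/2$. At scale $\mu>0$ they stand for the operators
\[
 \gamma_a^\mu=\mu^{-1/2}\int_0^\mu(c_a^*+c_a)\ud k,\qquad
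 y^\mu_{a,h,\pm}=\mu^{-3/2}\int_0^\mu k\,h(k/\mu)(c_a^*\pm c_a)\ud k.
\]
Every letter $x$ satisfies $\|x^\mu\|\le1$ and $\|[L,x^\mu]\|\le\mu$. With $\dot\gamma_a:=y_{a,1,-}$ we have $[L,\gamma^\mu_a]=\mu\dot\gamma_a^\mu$.

A \emph{word} is a sequence $w=(x_1,\dots,x_q)$ of letters of even length $q\ge0$. Its dimension is the sum of the dimensions of its letters, and is an integer. The only word of dimension zero is the empty one, and the words of dimension one are $(\gamma_a,\gamma_{a'})$.

We consider families $W=(W_w)$, where $W_w$ is an $\mathrm{End}(\spin)$-valued measure in the variable $t=(t_0,\dots,t_q)\in[0,\infty)^{q+1}$. With $|t|=\sum_it_i$, let
\[
 \|W\|_\theta:=\sum_w2^q\int\ue^{\theta|t|}\,|W_w|(\ud t).
\]
Such families are multiplied by concatenating the words and adding the two adjacent times. The norms are submultiplicative.

We call $W$ \emph{invariant} if, as a tensor in the indices $a$ of its letters, it is fixed by the following transformations:
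\begin{itemize}
\item the joint rotations generated by $S_j$ and $\tau^j$;
\item the orthogonal matrices that commute with all $\tau^j$;
\item conjugation of its values by the antiunitary operator on $\spin$ that maps $S_j$ to $-S_j$.
\end{itemize}
The invariant families of finite norm form a real Banach algebra $\alg_\theta$. We write $\alg=\alg_{1/4}$ and $\|\cdot\|=\|\cdot\|_{1/4}$.

The orthogonal matrices above form the group $\mathrm{Sp}(n)$, whose commutant is spanned by $1$ and the $\tau^j$. By Schur's lemma and the Wigner-Eckart theorem, an invariant element of $\mathrm{End}(\spin)$ is therefore a real scalar, and an invariant element of $\mathrm{End}(\spin)\otimes\C^{4n\times4n}$ is a real combination of $1$ and $M$. We may thus define real linear functionals $\jf$ and $\mathfrak x$ by
\begin{equation}\label{eq:j}
 \int W_{(\gamma_a,\gamma_{a'})}(\ud t)=\tfrac12\,\jf(W)M_{aa'}+\mathfrak x(W)\delta_{aa'}.
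\end{equation}
Let $I\in\alg$ be the element with the measures $\frac12M_{aa'}\delta_{t=0}$ on the words $(\gamma_a,\gamma_{a'})$, so that $\jf(I)=1$.

For $W\in\alg_\theta$ and $K=L+\lambda$ with $\lambda\ge-\theta\mu$, we define an operator on $\hilb_\mu$ by
\begin{equation}
 W^\mu(K):=\sum_w\int W_w(\ud t)\otimes\ue^{-t_0K/\mu}x_1^\mu\,\ue^{-t_1K/\mu}\cdots x_q^\mu\,\ue^{-t_qK/\mu}.
\end{equation}
The map $W\mapsto W^\mu(K)$ is multiplicative, $\|W^\mu(K)\|\le\|W\|_\theta$, and $\mu I^\mu(K)=I_\mu$. The operator $W^\mu(K)$ has a bounded commutator with $L$, so it preserves $D(L)$. It is norm continuous in $\lambda>-\theta\mu$.

The following proposition is the representation on which the proof rests. In it, $\nu=\rho\mu$, $P=P_\nu$ and $\bar P=1-P$.

\begin{prop}\label{prop:step}
There are analytic maps $W\mapsto\RG(W)\in\alg$, $W\mapsto A_W\in\alg_{1/2}$ and $W\mapsto e_W\in\R$, defined on a ball around $0\in\alg$ and vanishing at $0$, with the following property. For all $\mu>0$ and $K=L+\lambda$ with $\lambda\ge-\nu/8$, the operator $F=K+\mu W^\mu(K)$ on $\hilb_\mu$ can be written as
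\begin{equation}\label{eq:factor}
 F=(1-G^\#)\Big(F'\big(1+A_W^\nu(K)\big)\oplus\bar F\Big)(1-G),
\end{equation}
where $\bar F=\bar PF\bar P$, $G=\bar PGP$, $G^\#=PG^\#\bar P$, and
\[
 F'=K'+\nu\,\RG(W)^\nu(K'),\qquad K'=K+\nu e_W.
\]
We have $\|\bar F^{-1}\|\le2/\nu$, $\|G\|+\|G^\#\|\le C\|W\|$, $\|A_W\|_{1/2}\le1/2$ and $|e_W|\le1/16$.
\end{prop}

\begin{proof}
On the range of $\bar P$ we have $K\ge7\nu/8$. If $\|W\|\le\rho/8$, then $\bar F$ is invertible by a Neumann series, with the stated bound. Set $G=-\bar F^{-1}\bar PFP$ and $G^\#=-PF\bar P\bar F^{-1}$. Multiplying out gives~\eqref{eq:factor} with the Schur complement $\hat F=PFP-PF\bar P\bar F^{-1}\bar PFP$ in the first block.

By Lemma~\ref{lem:split},
\[
 \hat F=K+\nu V^\nu(K),\qquad V=\sum_{j\ge0}(-1)^jV_j(W,\dots,W)\in\alg_{3/4}.
\]
Lemma~\ref{lem:local} extracts from $V$ a constant $e_W=e(V)$, a multiple of $I$, and a term with the factor $K$ on the left, with coefficient $A_W=A(V)$:
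\[
 \hat F=K\big(1+A_W^\nu(K)\big)+\nu\big(e_W+\jf(V)I+Z(V)\big)^\nu(K).
\]
We now factor out $1+A_W$ on the right and add the constant to $K$. Since $\ue^{-tK/\nu}=\ue^{te_W}\ue^{-tK'/\nu}$, this gives $\hat F=F'(1+A_W^\nu(K))$ with
\begin{equation}\label{eq:RG}
 \RG(W):=\ue^{e_W|t|}\Big[\big(e_W+\jf(V)I+Z(V)\big)(1+A_W)^{-1}-e_W\Big].
\end{equation}
On a small enough ball, the bracket is a convergent power series in $W$ with values in $\alg_{1/2}$, and the bounds on $A_W$ and $e_W$ hold. Multiplication by $\ue^{e|t|}$ is analytic in $e$ as a map from $\alg_{1/2}$ to $\alg$ for $|e|<1/4$. Hence $\RG$ is analytic.
\end{proof}

If $F'$ is invertible, then so is $F$, and
\begin{equation}\label{eq:inverse}
 F^{-1}=(P+G)\big(1+A_W^\nu(K)\big)^{-1}F'^{-1}(P+G^\#)+\bar F^{-1}\bar P.
\end{equation}

\subsection{The flow of the coupling constant}

Let $\lin$ be the derivative of $\RG$ at $0$. Let $\mathfrak S\subset\alg$ be the closed subspace of elements supported on words of length two that contain a letter $y$.

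\begin{lem}\label{lem:lin}
For small enough $\rho$ there is a linear functional $\gf$ on $\alg$ with $\|\gf\|\le C_*$ such that
\begin{enumerate}[label=\alph*)]
\item $\lin I=I$, $\gf(I)=1$, $\gf\circ\lin=\gf$, and $\lin$ has norm at most $1/2$ on $\ker\gf$;
\item $\gf(W)=\jf(W)$ if $W$ is supported on words of length at most two;
\item $\lin\mathfrak S\subset\mathfrak S\subset\ker\gf$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq:RG}, $\lin W=\jf(V_0W)I+\mathcal CW$ with $\mathcal C=Z\circ V_0$. Lemmas~\ref{lem:split} and~\ref{lem:local}, together with $\sup_{t\ge0}t\ue^{t/2-t/(4\rho)}\le8\rho$, give
\begin{equation}\label{eq:linbounds}
 |\jf(V_0W)|+\|A(V_0W)\|_{1/2}\le C_*\|W\|,\qquad\|\mathcal CW\|\le C_*\rho\|W\|.
\end{equation}
As $M_{aa}=0$, we have $V_0I=I$, and hence $\mathcal CI=0$. Define $\gf=\sum_{i\ge0}\jf\circ V_0\circ\mathcal C^i$. Then $\gf(I)=1$ and $\gf\circ\lin=\gf$. For $W\in\ker\gf$ we have $\lin W=\mathcal CW-\gf(\mathcal CW)I$, which proves a). If $W$ is supported on words of length at most two, then $\jf(V_0W)=\jf(W)$ and $\mathcal CW\in\mathfrak S$. Since $\jf$ vanishes on $\mathfrak S$, this gives b) and c).
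\end{proof}

From now on $\rho$ is small enough for this lemma to apply. The number $g=\gf(W)$ is the running coupling constant. The next lemma, proved in the appendix, describes its evolution.

\begin{lem}\label{lem:normal}
There are $R_2,R_3\in\ker\gf$ such that, in the coordinates $(g,Y)\in\R\times\ker\gf$ defined by $W=gI+g^2R_2+g^3R_3+Y$, the map $\RG$ reads
\begin{equation}\label{eq:normal}
\begin{aligned}
 g'&=g+bg^2+b'g^3+\bigO\big(g^4+|g|\|Y\|+\|Y\|^2\big),\\
 Y'&=\lin Y+\bigO\big(g^4+|g|\|Y\|+\|Y\|^2\big).
\end{aligned}
\end{equation}
For a constant $c$ that does not depend on $\rho$,
\begin{equation}\label{eq:bprime}
 b'=cb^2-\tfrac n2b+\bigO_*(1).
\end{equation}
Furthermore, $e_W=\bigO(g^2+\|Y\|)$ and $A_W=g^2A_2+\bigO(|g|^3+\|Y\|)$, where
\begin{equation}\label{eq:A2}
 \langle\Omega_u,A_2^\nu(L+\lambda)\Omega_u\rangle=\kappa b+\bigO_*(1)\qquad\text{for }-\nu/8\le\lambda\le2\nu.
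\end{equation}
\end{lem}

We set
\begin{equation}
 p=p(\rho):=\frac{b^2-b'}b,\qquad\phi(g):=-\frac1g+p\log g,\qquad
 T_\Lambda^\rho:=\Lambda\,\ue^{c_f+\phi(J_\Lambda)}.
\end{equation}
The function $\phi$ is the usual approximate Fatou coordinate of a parabolic fixed point (see~\cite{BBS} for flows of this type in renormalisation theory). That $p=n/2$ will be shown at the very end. Until then we assume
\begin{equation}\label{eq:hyp}
 J=J_\Lambda\to0^+,\qquad T^\rho_\Lambda\to T\in[0,\infty)\qquad(\Lambda\to\infty).
\end{equation}
In the next two lemmas, $o(1)$ refers to $\Lambda\to\infty$.

\begin{lem}\label{lem:first}
There are integers $N=N(\Lambda)\to\infty$ such that, for large $\Lambda$, the operator $F=H_\Lambda(J)+\lambda$ on $\hilb$ has a representation~\eqref{eq:factor} with $\nu=\mu_N$, for all $\lambda\ge-\mu_N/8$. The element $W_N$ that takes the place of $\RG(W)$ has coordinates
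\[
 g_N=J(1+o(1)),\qquad\|Y_N\|=o(J),\qquad\phi(g_N)=\log(T_\Lambda^\rho/\mu_N)+o(1).
\]
The quantities $\|G\|^2$, $\|G^\#\|^2$, $\|A\|_{1/2}$ and $|e|$ of this step are $o(J)$, and $\|\bar F^{-1}\|\le2/\mu_N$.
\end{lem}

\begin{proof}
Let $r>0$ be small and $\nu=r\Lambda$. The part of the field $\gamma_a$ in~\eqref{eq:majorana} with $k>\nu$ has norm at most $\Lambda^{1/2}\|f\|_2$. The part with $k<\nu$ equals $\nu^{1/2}(\gamma_a^\nu+Cr\,y^\nu_{a,h,+})$ for a suitable $h$. So the proofs of Lemma~\ref{lem:split} and Proposition~\ref{prop:step} apply, with the shell $(\nu,\infty)$. They give power series in $J$, whose bounds $C(r)$ are uniform as long as $r$ stays away from zero.

The linear term of $V$ is $J(I+Y_r)$, with $Y_r\in\mathfrak S$ and $\|Y_r\|\le Cr$. It does not contribute to $A$ or $e$, so these are bounded by $C(r)J^2$, as are $\|G\|^2$ and $\|G^\#\|^2$. The quadratic term is supported on words of length at most two. Its functional $\jf$ is computed as in~\eqref{eq:V1} below, with $\int_r^\infty f^2\ud k/k$ in place of $b$. Hence, by Lemma~\ref{lem:lin},
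\[
 \Big|g_N-J-J^2\int_r^\infty\frac{f(k)^2}k\ud k\Big|\le C(r)J^3,\qquad\|Y_N\|\le CrJ+C(r)J^2.
\]
It follows that $|\phi(g_N)-\phi(J)-\log(1/r)-c_f|\le Cr+C(r)J$. Now choose $r=r_\Lambda\to0$ such that $r\Lambda=\mu_N$ for an integer $N$, and so slowly that $C(r)J\to0$ and $N\to\infty$.
\end{proof}

\begin{lem}\label{lem:flow}
There is an $m_0$, equal to $0$ if $T=0$, such that for large $\Lambda$ the elements $W_m=\RG^{N-m}(W_N)$ are defined for $m_0\le m\le N$. Their coordinates satisfy $g_m>0$, $\|Y_m\|\le Cg_m$ and
\begin{equation}\label{eq:sums}
 \|Y_m\|\le Cg_m^4+(3/4)^{N-m}\|Y_N\|,\qquad\sum_{l=m+1}^N\big(g_l^2+\|Y_l\|\big)\le Cg_m.
\end{equation}
For each $m\ge m_0$, $W_m$ converges in $\alg$ as $\Lambda\to\infty$. The limit does not depend on $f$ or on the choice of $J_\Lambda$ and $N(\Lambda)$. It is zero if $T=0$. If $T>0$, then
\begin{equation}\label{eq:gm}
 g_m=\frac1{bm}+\bigO\Big(\frac{\log m}{m^2}\Big).
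\end{equation}
\end{lem}

\begin{proof}
Fix a small $\delta>0$. As long as $0<g_m\le\delta$ and $\|Y_m\|\le\delta g_m$, equation~\eqref{eq:normal} gives
\[
 \tfrac12bg_m^2\le g_{m-1}-g_m\le2bg_m^2,\qquad\|Y_{m-1}\|\le\tfrac34\|Y_m\|+Cg_m^4.
\]
The condition on $Y$ holds at $m=N$ and is reproduced by this recursion. So~\eqref{eq:sums} holds until $g$ exceeds $\delta$, the sum of the $g_l^2$ being bounded by a telescopic sum.

By the choice of $p$,
\[
 \phi(g_{m-1})-\phi(g_m)=b+\bigO\big(g_m^2+\|Y_m\|/g_m\big).
\]
Summing this and using Lemma~\ref{lem:first}, we obtain, uniformly in $m$,
\begin{equation}\label{eq:abel}
 \phi(g_m)=\log(T^\rho_\Lambda/\mu_m)+\bigO(g_m)+o(1).
\end{equation}
Thus $g_m$ can reach $\delta/2$ only when $\mu_m\le CT_\Lambda^\rho$, which determines $m_0$. If $T=0$, then~\eqref{eq:abel} shows that $g_m\to0$, and hence $W_m\to0$, for each $m$. If $T>0$, we may take $m_0\ge2$, and~\eqref{eq:abel} implies~\eqref{eq:gm}.

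Let $T>0$, and let $\tilde W_m$ be a second trajectory, coming from data with the same $T$. Set
\[
 d_m=\limsup\big(|g_m-\tilde g_m|+\|Y_m-\tilde Y_m\|\big),
\]
where both cutoffs tend to infinity. Since $\phi'(g)\ge g^{-2}/2$ for small $g$, equations~\eqref{eq:sums}--\eqref{eq:abel} give $d_m\le Cm^{-3}$. The error terms in~\eqref{eq:normal} are analytic and may be differentiated. In the norm $|g|+\|Y\|$, the derivative of the map~\eqref{eq:normal} is therefore bounded by $1+2bg+C(g^2+\|Y\|)$ for small $g\ge0$ and $Y$. Hence
\[
 d_{m-1}\le\big(1+2/m+Cm^{-2}\log m\big)d_m.
\]
For $l>m$ this yields $d_m\le C(l/m)^2d_l\le C/l$. Letting $l\to\infty$ we find $d_m=0$, which proves both convergence and uniqueness of the limit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first turn the convergence of the $W_m$ into convergence of operators.

\begin{lem}\label{lem:conv}
Under the assumption~\eqref{eq:hyp}, $H_\Lambda(J)-\inf\sigma(H_\Lambda(J))$ converges in norm resolvent sense to a self-adjoint operator $H_T^\rho$, which depends neither on $f$ nor on the choice of $J_\Lambda$. We have $H_0^\rho=L$. For $T>0$, formula~\eqref{eq:asymp} holds for $H_T^\rho$ with an additional error of norm at most $C_*/(b\log\lambda)$.
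\end{lem}

\begin{proof}
\emph{A formula for the resolvent.} For $m_0<l\le N$, denote the objects that Proposition~\ref{prop:step} associates with $W_l$ and $\mu=\mu_l$ by $e_l,A_l,G_l,G_l^\#,\bar F_l$. Here $A_l$ stands for the operator on $\hilb_{\mu_{l-1}}$. The index $l=N+1$ refers to the step of Lemma~\ref{lem:first}. For $\lambda\ge\mu_{m_0}$ set
\[
 \lambda_l=\lambda-\sum_{i=m_0+1}^l\mu_{i-1}e_i,\qquad E_\Lambda=\lambda-\lambda_{N+1},\qquad
 F_l=L+\lambda_l+\mu_lW_l^{\mu_l}(L+\lambda_l),
\]
and $F_{N+1}=H_\Lambda(J)-E_\Lambda+\lambda$. The number $E_\Lambda$ does not depend on $\lambda$. Since $|e_i|\le1/16$, we have $\lambda_l\ge-\mu_{l-1}/8$. So~\eqref{eq:factor} holds with $F=F_l$ and $F'=F_{l-1}$.

The operator $F_{m_0}$ is invertible by a Neumann series, with $\|F_{m_0}^{-1}\|\le2/\mu_{m_0}$. By~\eqref{eq:inverse}, all $F_l$ are then invertible. In particular $H_\Lambda(J)-E_\Lambda\ge-\mu_{m_0}$. With $Q_l=P_{\mu_{l-1}}+G_l$ and $Q_l^\#=P_{\mu_{l-1}}+G_l^\#$, iteration of~\eqref{eq:inverse} gives
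\begin{equation}\label{eq:resolvent}
 R_\Lambda(\lambda):=F_{N+1}^{-1}=X_mF_m^{-1}X_m^\#+\sum_{l=m+1}^{N+1}X_l\bar F_l^{-1}(1-P_{\mu_{l-1}})X_l^\#,
\end{equation}
where $X_{N+1}=X^\#_{N+1}=1$ and
\[
 X_m=Q_{N+1}(1+A_{N+1})^{-1}\cdots Q_{m+1}(1+A_{m+1})^{-1},\qquad X_m^\#=Q^\#_{m+1}\cdots Q^\#_{N+1}.
\]

By Lemmas~\ref{lem:normal}--\ref{lem:flow},
\[
 \sum_{l>m}\big(\|G_l\|^2+\|G_l^\#\|^2+\|A_l\|\big)\le Cg_m.
\]
The range of $G_l$ is orthogonal to $\hilb_{\mu_{l-1}}$, so $\|Q_l\|^2\le1+\|G_l\|^2$. For $l>m$, the product $\Pi=Q_l\cdots Q_{m+1}$ satisfies $P_{\mu_m}\Pi\Psi=\Psi$ for $\Psi\in\hilb_{\mu_m}$. Therefore
\begin{equation}\label{eq:Pi}
 \|\Pi\Psi-\Psi\|^2=\|\Pi\Psi\|^2-\|\Psi\|^2\le Cg_m\|\Psi\|^2.
\end{equation}
The same argument applies to the adjoint of $X_m^\#$. We conclude that
\begin{equation}\label{eq:X}
 \|X_m-P_{\mu_m}\|+\|X_m^\#-P_{\mu_m}\|\le Cg_m^{1/2}.
\end{equation}
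The sum in~\eqref{eq:resolvent} has norm at most $C/\mu_m$. Iterating~\eqref{eq:inverse} from $m$ down to $m_0$ shows in the same way that $\|F_m^{-1}\|\le C$, uniformly in $m$ and $\Lambda$. Hence
\begin{equation}\label{eq:approx}
 \|R_\Lambda(\lambda)-F_m^{-1}P_{\mu_m}\|\le C\big(g_m^{1/2}+\mu_m^{-1}\big).
\end{equation}

\emph{Convergence.} For fixed $m$, both $W_m$ and $\lambda_m$ converge as $\Lambda\to\infty$, by Lemma~\ref{lem:flow}. So $F_m^{-1}$ converges in norm. Taking first $\Lambda\to\infty$ and then $m\to\infty$ in~\eqref{eq:approx}, we see that $R_\Lambda(\lambda)$ has a norm limit $R(\lambda)$, which is independent of $f$ and $J_\Lambda$. If $T=0$, then $F_m^{-1}$ tends to $(L+\lambda)^{-1}$ on $\hilb_{\mu_m}$, and $R(\lambda)=(L+\lambda)^{-1}$.

Let $T>0$. In the following estimates the limit $\Lambda\to\infty$ is taken first. Then $\|Y_l\|\le Cg_l^4$ and $|e_l|\le Cg_l^2$, so~\eqref{eq:gm} gives $|\lambda_m-\lambda|\le Cg_m^2\mu_m$. For $\mu_{m-1}<\lambda\le\mu_m$ and large $m$ we obtain
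\begin{equation}\label{eq:Fm}
 \lambda F_m^{-1}=\frac\lambda{L+\lambda}-g_m\frac1{L+\lambda}I_{\mu_m}\frac\lambda{L+\lambda}+\bigO(g_m^2).
\end{equation}
For $\Psi\in\hilb_{\mu_m}$ we have $X_l^\#\Psi=\Psi$ for all $l\ge m$, and~\eqref{eq:resolvent} reduces to
\begin{equation}\label{eq:low}
 R_\Lambda(\lambda)\Psi=X_mF_m^{-1}\Psi.
\end{equation}
By~\eqref{eq:X},~\eqref{eq:Fm} and~\eqref{eq:low}, $\lambda R(\lambda)\Psi\to\Psi$ as $\lambda\to\infty$ on the dense set $\bigcup_m\hilb_{\mu_m}$. As $\lambda R(\lambda)$ is uniformly bounded for $\lambda\ge2\mu_{m_0}$, this holds for all $\Psi$. The self-adjoint pseudo-resolvent $R(\lambda)$ thus has trivial kernel, and is the resolvent of a self-adjoint operator. Norm convergence and the uniform lower bound imply that $\inf\sigma(H_\Lambda(J))-E_\Lambda$ converges. We may therefore replace $E_\Lambda$ by the ground state energy. This defines $H_T^\rho$, and changes $\lambda R(\lambda)$ only by $\bigO(1/\lambda)$.

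\emph{High energies.} Let again $\mu_{m-1}<\lambda\le\mu_m$, so that $g_m\log\lambda\to1$ as $\lambda\to\infty$. Expanding $X_m$ to first order in the $A_l$ and using~\eqref{eq:Pi} gives
\[
 P_{\mu_m}X_m=P_{\mu_m}-\sum_{l>m}P_{\mu_m}A_lP_{\mu_m}+\bigO(g_m^{3/2}).
\]
Apply Lemma~\ref{lem:split} with $j=0$ and the ratio $\mu_m/\mu_{l-1}$. It shows that $P_{\mu_m}A_lP_{\mu_m}$ is a scalar function of $L$, up to an error $\bigO((g_l^2+\|Y_l\|)\mu_m/\mu_{l-1})$. For $l=m+1$ this bound is trivial, and the term $l=N+1$ vanishes as $\Lambda\to\infty$. The errors add up to $\bigO(g_m^2)$. By~\eqref{eq:normal}, $\sum_{l>m}g_l^2=g_m/b+\bigO(g_m^2)$. So~\eqref{eq:A2} gives
\[
 \sum_{l>m}P_{\mu_m}A_l\Omega_u=g_m\big(\kappa+\bigO_*(1/b)\big)\Omega_u+\bigO(g_m^2).
\]
Insert this and~\eqref{eq:Fm} into~\eqref{eq:low} with $\Psi=\Omega_u$, and apply $P_\lambda$. Since $P_\lambda I_{\mu_m}\Omega_u=I_\lambda\Omega_u$, the last claim follows.
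\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\rho$, the last statement of Lemma~\ref{lem:conv} implies that $H_1^\rho\ne L$. Suppose that $p(\rho)<p(\tilde\rho)$ for two small ratios $\rho,\tilde\rho$. Choose $J_\Lambda\to0$ with $T^\rho_\Lambda=1$. Then $T_\Lambda^{\tilde\rho}=J_\Lambda^{p(\tilde\rho)-p(\rho)}\to0$. By Lemma~\ref{lem:conv}, the same operators converge both to $H_1^\rho$ and to $L$, a contradiction. So $p$ does not depend on $\rho$. On the other hand,~\eqref{eq:bprime} gives
\[
 p=(1-c)b+\tfrac n2+\bigO_*(1/b).
\]
Letting $\rho\to0$, we find $c=1$ and $p=n/2$.

Thus $T_\Lambda^\rho=T_K(\Lambda,J_\Lambda)$. If this stays bounded as $\Lambda\to\infty$, then $J_\Lambda\to0$, so the hypothesis of a) implies~\eqref{eq:hyp}. Lemma~\ref{lem:conv} now proves a) and $H_0=L$, with $H_T=H_T^\rho$. Being the limit of the same operators for every $\rho$, $H_T$ does not depend on $\rho$. Letting $\rho\to0$ in the error term of Lemma~\ref{lem:conv} proves~\eqref{eq:asymp}.

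The scaling relation in b) follows from $H_{s\Lambda}(J)=sU_sH_\Lambda(J)U_s^*$ and $T_K(s\Lambda,J)=sT_K(\Lambda,J)$. It implies that $z_T(\lambda)=\langle\Omega_u,\lambda(H_T+\lambda)^{-1}\Omega_u\rangle$ is a function of $\lambda/T$. If $H_T=H_{T'}$ with $0<T<T'$, then $z_T(\lambda T'/T)=z_T(\lambda)$ for all $\lambda$. Since $z_T$ tends to one at infinity, it would be identically one, contradicting~\eqref{eq:asymp}. The same contradiction arises if $H_T=H_0$ with $T>0$.
\end{proof}

\appendix
\section{Technical Lemmas}

We write $V^{[d]}$, $V^{[\le d]}$ and $V^{[\ge d]}$ for the parts of $V$ supported on words of the indicated dimensions.

\begin{lem}\label{lem:split}
Let $\rho\le1/8$, $\nu=\rho\mu$, $P=P_\nu$ and $\bar P=1-P$. There are multilinear maps $V_j:\alg^{j+1}\to\alg_{3/4}$, $j\ge0$, independent of $\mu$ and $\lambda$, such that for $K=L+\lambda$ with $\lambda\ge-\nu/8$
\[
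 \nu V_j(W_0,\dots,W_j)^\nu(K)=\mu^{j+1}PW_0^\mu(K)\,\bar PK^{-1}\,W_1^\mu(K)\cdots\bar PK^{-1}\,W_j^\mu(K)P.
\]
For $j=0$ this identity holds for $\lambda\ge-\mu/4$. The maps satisfy
\[
 \|V_j(W_0,\dots,W_j)\|_{3/4}\le\frac1\rho\Big(\frac4\rho\Big)^j\prod_i\|W_i\|,\qquad
 \big\|(V_0W)^{[\ge d]}\big\|_{1/(4\rho)}\le\frac{(4\rho)^d}\rho\|W\|.
\]
\end{lem}

\begin{proof}
Split every letter $x^\mu$ into its parts with $k<\nu$ and with $\nu<k<\mu$. The first is $\rho^{\dim x}$ times a letter of the same kind at scale $\nu$, with $h$ replaced by $h(\rho\,\cdot)$. The second, the shell part, has norm at most one. Split $L=L_<+L_>$ in the same way, and write
\[
 \bar PK^{-1}=\int_0^\infty\ue^{-s(L_<+\lambda)}\,\bar P\ue^{-sL_>}\ud s,\qquad\|\bar P\ue^{-sL_>}\|\le\ue^{-\nu s}.
\]
Expand the product. In each term, anticommute all shell operators to the right and take their vacuum expectation. This expectation vanishes if the number of shell letters is odd. Otherwise it is a real continuous function of the times, bounded by $\prod_i\ue^{-\nu s_i}$. What remains is a word at scale $\nu$. Its times are the sums of the original times between consecutive surviving letters, measured in units of $1/\nu$. This defines $V_j$. Invariance is preserved, because $L_>$ and the vacuum are invariant under orthogonal transformations of the index $a$.

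A word of length $q$ produces $2^q$ terms, and this factor is contained in the norm of $W$. In a term whose surviving letters have total dimension $d$, these letters carry the weight $\prod2\rho^{\dim x}\le(4\rho)^d\le1$. The weight $\ue^{|t|/4}$ becomes $\ue^{|t|/(4\rho)}$ in the new units, and $1/(4\rho)\ge3/4$. Each integral over $s$ contributes at most $\mu\int_0^\infty\ue^{-\nu s/4}\ud s=4/\rho$. The remaining prefactor is $\mu/\nu=1/\rho$.
\end{proof}

\begin{lem}\label{lem:local}
There are bounded linear maps $e:\alg_{3/4}\to\R$ and $A,Z:\alg_{3/4}\to\alg_{1/2}$ such that, on $D(L)\cap\hilb_\nu$ and for $\lambda\ge-\nu/2$,
\[
 V^\nu(K)=e(V)+\jf(V)I^\nu+\frac K\nu A(V)^\nu(K)+Z(V)^\nu(K).
\]
They vanish on $I$. Moreover, $Z(V)-V^{[\ge2]}\in\mathfrak S$, and
\[
 \|A(V)\|_{1/2}\le\big\||t|V^{[\le1]}\big\|_{1/2},\qquad
 \big\|Z(V)-V^{[\ge2]}\big\|_{1/2}\le2\big\||t|V^{[1]}\big\|_{1/2}.
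\]
\end{lem}

\begin{proof}
We may take $\nu=1$. For the empty word we use
\begin{equation}\label{eq:empty}
 \ue^{-tK}=1-K\int_0^t\ue^{-sK}\ud s.
\end{equation}
For words of dimension one, let $w_s(x,x')=\ue^{-st_0K}x\,\ue^{-st_1K}x'\ue^{-st_2K}$. Since $\gamma_aK=K\gamma_a-\dot\gamma_a$,
\[
 \frac{\ud}{\ud s}w_s(\gamma_a,\gamma_{a'})=-|t|Kw_s(\gamma_a,\gamma_{a'})+(t_1+t_2)w_s(\dot\gamma_a,\gamma_{a'})+t_2w_s(\gamma_a,\dot\gamma_{a'}).
\]
Integrate this over $s\in[0,1]$ and then against $V$. By~\eqref{eq:j} and $\gamma_a^2=1$, the boundary term at $s=0$ is $\jf(V)I+4n\,\mathfrak x(V)$. The constants define $e(V)$, and the terms with $K$ on the left define $A(V)$. The terms with $\dot\gamma$, together with $V^{[\ge2]}$, define $Z(V)$. The bounds can be read off from these formulas.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
We evaluate the shell expectations by Wick's theorem. In units of $\nu$, a line that joins the shell parts of $\gamma_a$ and $\gamma_{a'}$ across a time $t$ contributes $\delta_{aa'}\Delta(t)$, where
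\[
 \Delta(t)=\int_1^{1/\rho}\ue^{-kt}\ud k\le\frac{\ue^{-t}}t.
\]
We have
\[
 \int_0^\infty\Delta\,\ud t=b,\qquad
 \tilde b:=\int_0^\infty t\Delta^2\ud t=\log\frac{(1+\rho)^2}{4\rho}=b+\bigO_*(1).
\]
Lines within a single factor $I$ vanish, since $M_{aa}=0$. The projections $\bar P$ retain exactly those terms in which every gap between two factors is crossed by a line.

\emph{Second order.} The term of $I$ with one shell letter $\zeta$ is $\sum M_{aa'}\gamma_a\zeta_{a'}=\sum M_{aa'}\zeta_a\gamma_{a'}$. Using~\eqref{eq:spin}, we find that $V_1(I,I)$ consists of the measures
\begin{equation}\label{eq:V1}
 \kappa\Delta(t)^2\ud t\ \text{ on the empty word},\qquad
 (M^2)_{aa'}\Delta(t_1)\ud t_1\ \text{ on }(\gamma_a,\gamma_{a'}),
\end{equation}
with $t_0=t_2=0$ in the second case. By~\eqref{eq:spin}, $\jf(-V_1(I,I))=b$. The maps $A$, $e$ and $Z$ vanish on $V_0I=I$. So $A_W$ and $e_W$ are $\bigO(g^2+\|Y\|)$, and~\eqref{eq:RG} gives
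\[
 \RG(gI)=gI+g^2(bI+Z_2)+\bigO(g^3),\qquad Z_2=-Z(V_1(I,I))\in\mathfrak S.
\]
As $\int t\Delta(t)\ue^{t/2}\ud t\le2$, we have $\|Z_2\|\le C_*$. Put $R_2=\sum_{i\ge0}\lin^iZ_2$. Then $R_2\in\mathfrak S$ and $\|R_2\|\le C_*$, and the term of order $g^2$ in $Y'$ vanishes. The term of order $g^3$ in $Y'$ equals $(\lin-1)R_3$ plus an element of $\ker\gf$ that is independent of $R_3$. It vanishes for a unique $R_3$, by L	emma~\ref{lem:lin}. This proves~\eqref{eq:normal}.

The coefficient of $g^2$ in $A_W$ is $A_2=-A(V_1(I,I))+A(V_0R_2)$. By~\eqref{eq:linbounds},~\eqref{eq:empty} and~\eqref{eq:V1}, it is the sum of an element of norm at most $C_*$ and the measure on the empty word that represents
\begin{equation}\label{eq:Ascalar}
 \kappa\int_0^\infty\Delta(t)^2\int_0^t\ue^{-sK/\nu}\ud s\,\ud t
 =\kappa\int_1^{1/\rho}\!\!\int_1^{1/\rho}\frac{\ud k\,\ud k'}{(k+k')(k+k'+K/\nu)}.
\end{equation}
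This measure has total mass $\kappa\tilde b$. For $K=\lambda\in[-\nu/8,2\nu]$, the right side of~\eqref{eq:Ascalar} is $\kappa b+\bigO_*(1)$. This proves~\eqref{eq:A2}.

\emph{Third order.} In~\eqref{eq:RG}, the factor $\ue^{e_W|t|}$ acts trivially on $I$, so it contributes only from order $g^4$ on. The same is true of the products $e_WA_W$ and $Z(V)A_W$. With
\[
 V^{(3)}=V_2(I,I,I)-V_1(I,R_2)-V_1(R_2,I),
\]
and since $\gf(\lin R_3)=0$, we therefore have
\[
 b'=\jf(V^{(3)})+\gf\big(Z(V^{(3)})\big)-\gf(IA_2).
\]
By Lemma~\ref{lem:lin} and~\eqref{eq:Ascalar}, $\gf(IA_2)=\kappa\tilde b+\bigO_*(1)$. Only words of length at least four contribute to $\gf(Z(V^{(3)}))$.

Consider first the terms with $R_2$. They contain at least one line, so they give words of length at most two. They contribute to $\jf$ only if there is exactly one line and it ends on a letter $y$. In units of $\mu$, such a line carries an extra factor $k$. So these terms are bounded by
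\[
 C_*\|R_2\|\int_\rho^1k\int_0^\infty\ue^{-ks}\ud s\,\ud k\le C_*.
\]

In $V_2(I,I,I)$, number the factors $1,2,3$ and let $s,s'$ be the lengths of the two gaps. The possible sets of lines are the following.
\begin{itemize}
\item A single line $13$. This gives words of length four, with norm at most $C_*\iint\Delta(s+s')\ue^{(s+s')/2}\ud s\,\ud s'\le C_*$ in $\alg_{1/2}$.
\item The pairs $\{12,23\}$, $\{12,13\}$ and $\{13,23\}$. The time integral of the first is $b^2$. Each of the other two gives
\[
 \int_1^{1/\rho}\!\!\int_1^{1/\rho}\frac{\ud k\,\ud k'}{k(k+k')}=\frac{b^2}2,
\]
by symmetrisation in $k,k'$. The matrix factors do not depend on $\rho$, so these terms contribute $cb^2$ to $\jf$.
\item Two lines $13$. The time integral is $\iint\Delta(s+s')^2\ud s\,\ud s'=\tilde b$. The spin matrix $S_l$ of the middle factor is replaced by $\frac n2\sum_jS_jS_lS_j=(\kappa-\frac n2)S_l$. The contribution to $\jf$ is $(\kappa-\frac n2)\tilde b$.
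\item Three lines. This gives the empty word, which does not contribute.
\end{itemize}
Altogether $b'=cb^2+(\kappa-\frac n2)\tilde b-\kappa\tilde b+\bigO_*(1)$, which is~\eqref{eq:bprime}.
\end{proof}

\end{document}
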